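# Surfaces below the Severi line: Reid's conjectures and the slope of fibred threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two conjectures of Reid on minimal complex surfaces of general type with $K^2<4\chi$. First, if $K^2\le\frac{4g}{g+1}\chi-17(g+1)^3$, the surface has a fibration of genus at most $g$. The leading coefficient is optimal. Second, the topological fundamental group is finite or is, up to finite groups, that of a curve. We also extend the Severi inequality to surfaces with generically large fundamental group, and we show that the asymptotically sharp lower bound for the slope of a fibred threefold is $12$.

## 1. Introduction

We work over $\mathbb C$. Throughout, $S$ is a smooth minimal surface of general type, $K=K_S$ and $\chi=\chi(\mathcal O_S)$. A *fibration* is a morphism with connected fibres onto a smooth curve.

Let $f:T\to B$ be a relatively minimal fibred threefold with general fibre $F$ of general type. Improving on Ohno [Oh], Barja [Ba] proved
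$$K_{T/B}^3\ge\bigl(9-O(1/p_g(F))\bigr)\deg f_*\omega_{T/B}$$
when the canonical map of $F$ is generically finite and $F$ has no pencil of curves of gonality at most four. The $9$ is three times the $3$ in Castelnuovo's inequality $K^2\ge3p_g-7$. That same $3$ limits the known structure theory of surfaces with small $K^2$. Reid conjectured that the true threshold is $4$.

**Conjecture 1** [Re2, (0.0)]. There are rational numbers $a_2<a_3<\cdots$ tending to $4$, and numbers $b_g$, such that $K^2\le a_g\chi-b_g$ implies that $S$ has a pencil of curves of genus at most $g$.

**Conjecture 2** [Re1, Conjecture 4]. If $K^2<4\chi$, the fundamental group of $S$ is finite or agrees, up to finite groups, with that of a curve.

### Previous results

For $K^2<3\chi$, the structure theory is due to Horikawa, Reid, Beauville and Xiao, and it gives Conjecture 2 for the algebraic fundamental group; see [MP1]. Xiao [X2] proved Conjecture 1 for hyperelliptic surfaces, with $a_g=4g/(g+1)$.

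Pardini [Pa] proved the Severi inequality $K^2\ge4\chi$ for surfaces of maximal Albanese dimension. With [X1], it gives Conjecture 1 for irregular surfaces, and the algebraic form of Conjecture 2 for surfaces with an irregular étale cover [MP2, Proposition 5.3.3]. The general case has remained open; see [Fa] for a recent account of the topological form.

For threefolds, Hu and Zhang [HZ1] proved the slope bound $4K_F^2/(K_F^2+4)$ with no further hypothesis on $F$. For fibrations of maximal Albanese dimension they obtained the constant $12$, with the relative Euler characteristic in place of the degree [HZ2].

### New results

**Theorem A.** *If $K^2<4\chi-10\chi^{3/4}$, then $S$ has a unique fibration whose genus $g_0$ satisfies $8(g_0-1)^2<K^2$. Moreover,*
$$g_0<\sqrt\chi,\qquad 4\chi-K^2<\frac{4\chi}{g_0}+4g_0. \tag{1}$$
*Conjecture 1 holds, with a fibration as the pencil, for*
$$a_g=\frac{4g}{g+1},\qquad b_g=17(g+1)^3.$$
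*No larger value of $a_g$ is possible.*

**Theorem B.** *If some point of the universal cover of $S$ lies on no compact curve, then $K^2\ge4\chi$.*

This contains Pardini's theorem. It assumes nothing about finite quotients or linear representations of $\pi_1(S)$.

**Theorem C.** *Suppose $K^2=(4-\varepsilon)\chi$ with $\varepsilon>0$. Then one of the following holds for the topological fundamental group.*

1. *$\pi_1(S)$ is finite, of order at most $(10/\varepsilon)^4$.*
2. *There is a fibration $S\to B$ such that $\pi_1(S)$ surjects with finite kernel onto the orbifold fundamental group of $B$, and this group is infinite.*

*In particular, every $S$ with $p_g=0$ and $K^2\le3$ has finite fundamental group.*

The last statement covers numerical Godeaux and Campedelli surfaces. It answers the finiteness part of [BCGP, Question 0.3].

Let $\gamma(S)$ be the least genus of a fibration of $S$, or $\infty$ if there is none. Put
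$$\eta(S)=\frac{2}{\gamma(S)-1}+\frac{20}{(K_S^2)^{1/4}}.$$

**Theorem D.** *Let $f:T\to B$ be a fibration of a projective threefold with canonical singularities, with $K_T$ nef over $B$. Suppose the general fibre is of general type, with minimal resolution $S$. Then*
$$K_{T/B}^3\ \ge\ \frac{12}{1+3\eta(S)}\,\deg f_*\omega_{T/B}.$$
*The constant $12$ is optimal, and a loss of order $1/\gamma(S)$ is unavoidable.*

Theorem D is asymptotic and does not replace the bounds of [Ba, HZ1] for small invariants. We do not claim that the exponent $3/4$ in Theorem A is optimal.

### Method

Two general canonical curves meet in a set that satisfies the Cayley–Bacharach condition for cubics. We bound the size of this set from below by the rank of a Koszul matrix. We then estimate that rank by degenerating a small neighbourhood of a general point of $S$ to a chain of scrolls. Section 5 carries the estimate over to the universal cover.

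The matrix is a variant of the Koszul flattenings of Landsberg and Ottaviani [LO]. Its use here was suggested by the fact that these flattenings detect generic tensor rank up to almost twice the dimension [KMW]. The first degeneration is the familiar one from generic initial ideals and Okounkov bodies. Lemma 3.1 is a standard Seshadri argument [EL, HK], and Lemma 5.3 is in the spirit of [Ta]. The use of finite covers in Section 6 goes back to Reid.

## 2. A Clifford inequality for surfaces

When $p_g(S)>0$, let $\mu(S)$ be the largest multiplicity of a canonical divisor at a general point of $S$.

**Theorem 2.1.** *Let $V\subset H^0(S,K)$ have dimension $N\ge1$. Let $X\to S$ be a sequence of blow-ups on which the moving part $L$ of $V$ is base point free. Then*
$$L^2\ \ge\ 4N-4\mu(S)-8-3N^{3/4}.$$

### 2.1. The Koszul matrix

Let $V$ be any vector space of dimension $N$, and put $\Lambda=\bigwedge^\bullet V$. For $p\in V^*$, let $\iota_p$ be contraction with $p$. For a finite family $\Gamma=(p_1,\dots,p_d)$ in $V^*$, define
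$$\Phi_\Gamma:\Lambda\otimes V\to\Lambda^{\oplus d},\qquad \alpha\otimes v\mapsto\bigl(p_i(v)\,\iota_{p_i}\alpha\bigr)_i,$$
and set
$$\nu(\Gamma)=2^{-N}\dim\ker\Phi_\Gamma .$$
This number is unchanged by $GL(V)$ and by rescaling the $p_i$. It does not increase when points are added or slightly perturbed.

**Lemma 2.2.** *Suppose $\sum_i\lambda_ip_i^3=0$ in $\operatorname{Sym}^3V^*$, with all $\lambda_i$ and $p_i$ nonzero. Then $d\ge4(N-\nu(\Gamma))$.*

*Proof.* Write $[\alpha]$ for the top-degree coefficient of $\alpha\in\Lambda$. For $p\ne0$, the image of $\iota_p$ is $\Lambda_p=\bigwedge^\bullet\ker p$, of dimension $2^{N-1}$. Choose $e$ with $p(e)=1$. The bilinear form $B_p(\alpha,\beta)=[e\wedge\alpha\wedge\beta]$ on $\Lambda_p$ is nondegenerate. For $\alpha,\beta\in\Lambda$ we have $\alpha-e\wedge\iota_p\alpha\in\Lambda_p$, so
$$B_p(\iota_p\alpha,\iota_p\beta)=[\alpha\wedge\iota_p\beta].$$

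Give $\bigoplus_i\Lambda_{p_i}$ the nondegenerate form $\bigoplus_i\lambda_iB_{p_i}$. The pairing of $\Phi_\Gamma(\alpha\otimes v)$ with $\Phi_\Gamma(\beta\otimes w)$ is
$$\sum_i\lambda_i\,p_i(v)\,p_i(w)\,[\alpha\wedge\iota_{p_i}\beta].$$
This vanishes, because $p(v)p(w)[\alpha\wedge\iota_p\beta]$ is a cubic form in $p$. So the image of $\Phi_\Gamma$ is totally isotropic, and $2^N(N-\nu(\Gamma))\le\frac12\,d\,2^{N-1}$. ∎

Let $\phi:U\to V^*$ be a holomorphic map from a two-dimensional complex manifold, not necessarily compact or connected. A *slice* is a finite, possibly empty, set of transverse common zeros of two functions $\langle\phi,s_1\rangle$ and $\langle\phi,s_2\rangle$, where $s_1,s_2\in V$. Let $\nu(\phi)$ be the minimum of $\nu(\phi(\Gamma))$ over all slices $\Gamma$.

Call $\psi:U'\to V^*$ a *limit* of $\phi$ if, on every relatively compact open subset of $U'$, it is a uniform limit of maps $h_t\cdot(g_t\circ\phi\circ j_t)$. Here $j_t$ is an open embedding into $U$, $g_t\in GL(V^*)$, and $h_t$ is a nowhere zero holomorphic function. Transverse zeros persist under small perturbations. Hence
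$$\nu(\phi)\le\nu(\psi)\quad\text{if $\psi$ is a limit of $\phi$.}\tag{2}$$

### 2.2. The local estimate

Now let $V$ be an $N$-dimensional space of holomorphic functions on a connected open set $U\subset\mathbb C^2$, and let $\phi:U\to V^*$ be evaluation. Let $\mu$ be the largest multiplicity of a nonzero element of $V$ at a general point. Order exponents $(i,j)$ first by $i+j$ and then by $j$.

**Lemma 2.3.** *There are affine coordinates $(z,u)$, centred at a point where all jet maps of $V$ have their maximal rank, in which the least exponents of the nonzero elements of $V$ form a set*
$$A=\{(i,j):0\le j\le h,\ 0\le i<a_j\},\qquad \mu+1=a_0>a_1>\dots>a_h\ge1 .$$

*Proof.* Take a point where all jet maps have maximal rank. The leading forms of degree $m$ at this point make up a space of binary forms, of some dimension $c_m$. At a general point of $\mathbb P^1$ such a space has vanishing sequence $0,1,\dots,c_m-1$. In general linear coordinates, the set of least exponents is therefore
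$$A=\{(i,j):j<c_{i+j}\}.$$
The conditions used are open, so the same set occurs at all nearby points.

An exponent $\alpha$ lies outside $A$ exactly when $\partial^\alpha\phi$ is a combination of the $\partial^\beta\phi$ with $\beta<\alpha$. The $\partial^\beta\phi$ with $\beta\in A$ form a frame, so the coefficients can be taken holomorphic. Differentiating such a relation shows that $\alpha+(1,0)$ and $\alpha+(0,1)$ also lie outside $A$. Thus $A$ is a Young diagram.

Finally, if $(i,j)\in A$ and $j\ge1$, then $(i+1,j-1)\in A$. So the row lengths decrease strictly, and $a_0-1=\mu$. ∎

**Proposition 2.4.** $\ \nu(\phi)\le\mu+2+\frac34N^{3/4}$.

*Proof.* If $h=0$, then $\nu(\phi)\le N=\mu+1$. Assume $h\ge1$.

**Step 1: degeneration to a chain of scrolls.** Choose a basis $v_{ij}=z^iu^j+(\text{later terms})$ of $V$, indexed by $A$. For an integer $k>\mu$,
$$t^{-ki-(k+1)j}\,v_{ij}(t^kz,t^{k+1}u)\longrightarrow z^iu^j\qquad(t\to0).$$
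So the monomial map $\phi_0=(z^iu^j)_{(i,j)\in A}$ on $\mathbb C^2$ is a limit of $\phi$.

Let $Y^\circ$ be the disjoint union of $h$ copies of $\mathbb C\times\mathbb C^*$, indexed by $l=1,\dots,h$. Map the $l$-th copy to $\mathbb C^2$ by $(z,u)\mapsto(z,t^{-l}u)$. On each relatively compact open subset of $Y^\circ$, this is an open embedding for small $t$. We have
$$t^{l(l-1)/2}\cdot t^{j(j+1)/2}\cdot z^i(t^{-l}u)^j=t^{(j-l)(j-l+1)/2}z^iu^j .$$
Hence $\phi_0$ has a limit $\psi:Y^\circ\to V^*$. On the $l$-th copy, its $(i,j)$ coordinate is $z^iu^j$ for $j\in\{l-1,l\}$, and zero otherwise. By (2), it suffices to bound $\nu(\psi)$.

Put $L_j=\mathcal O_{\mathbb P^1}(a_j-1)$ and $V_j=H^0(L_j)$, and identify $V$ with $\bigoplus_j V_j$. Let
$$Y=\bigcup_{l=1}^hY_l\subset\mathbb P(L_0\oplus\dots\oplus L_h),\qquad Y_l=\mathbb P(L_{l-1}\oplus L_l).$$
This is a locally trivial bundle over $\mathbb P^1$ whose fibre is a chain of $h$ lines spanning $\mathbb P^h$. Consequently
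$$H^1(Y,\mathcal O_Y)=0,\qquad H^0(Y,\mathcal O(1))=V,$$
and $V$ generates $\mathcal O(1)$. The manifold $Y^\circ$ is dense and open in $Y$, and $\psi$ is evaluation on it.

**Step 2: reduction to Koszul cycles.** Let
$$\delta:\Lambda\otimes H^0(Y,\mathcal O(m))\to\Lambda\otimes H^0(Y,\mathcal O(m+1))$$
be the Koszul differential. At each point it is contraction with the evaluation functional, so $\delta^2=0$. Let $Z$ be its kernel on $\Lambda\otimes V$.

General $s_1,s_2\in V$ have a finite reduced common zero scheme $\Gamma\subset Y^\circ$, which is a slice. The sequence
$$0\to\mathcal O(-2)\to\mathcal O(-1)^{\oplus2}\to I_\Gamma\to0 \tag{3}$$
is exact. Since $H^1(\mathcal O_Y)=0$, it gives $H^0(I_\Gamma(2))=s_1V+s_2V$.

The map $\Phi_\Gamma$ is $\xi\mapsto(\delta\xi)|_\Gamma$. So for $\xi\in\ker\Phi_\Gamma$ we can write $\delta\xi=s_1\xi'+s_2\xi''$, where $(\xi',\xi'')$ lies in
$$Q=\{(\xi',\xi'')\in(\Lambda\otimes V)^{\oplus2}:s_1\delta\xi'+s_2\delta\xi''=0\}.$$
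Thus $\dim\ker\Phi_\Gamma\le\dim Z+\dim Q$.

By (3), each element of $Q$ determines a unique $\zeta\in\Lambda\otimes V$ with $\delta\xi'=s_2\zeta$ and $\delta\xi''=-s_1\zeta$. Applying $\delta$ shows that $\zeta\in Z$. The resulting map $Q\to Z$ has kernel $Z^{\oplus2}$. Therefore $\dim Q\le3\dim Z$, and
$$\nu(\psi)\le2^{2-N}\dim Z. \tag{4}$$

**Step 3: counting the cycles.** For $z\in\mathbb P^1$, let $\iota_j=\iota_j(z)$ be contraction with evaluation at $z$ on the summand $V_j$. Write $\xi=\sum_j\xi_j$ with $\xi_j\in\Lambda\otimes V_j$. In fibre coordinates $(x:y)$ on $Y_l$,
$$\delta\xi=(x\iota_{l-1}+y\iota_l)(x\xi_{l-1}+y\xi_l).$$
So every $\xi\in Z$ satisfies
$$\iota_j\xi_j=0\quad(j\ge0),\qquad \iota_{j-1}\xi_j+\iota_j\xi_{j-1}=0\quad(j\ge1).$$

Filter $Z$ by the conditions $\xi_0=\dots=\xi_{j-1}=0$. On the $j$-th step, $\xi_j$ is killed by $\iota_j$, and also by $\iota_{j-1}$ if $j\ge1$. So the $j$-th graded piece embeds in $H^0(\mathbb P^1,\bigwedge^\bullet M_j\otimes L_j)$, where
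$$M_0=\ker(V\otimes\mathcal O\to L_0),\qquad M_j=\ker(V\otimes\mathcal O\to L_{j-1}\oplus L_j)\quad(j\ge1).$$

The kernel of $V_j\otimes\mathcal O\to L_j$ is $\mathcal O(-1)^{a_j-1}$. Let $\beta_n$ be the number of heads in $n$ fair coin tosses. Since $M_0=\mathcal O(-1)^{a_0-1}\oplus\mathcal O^{N-a_0}$,
$$h^0(\textstyle\bigwedge^\bullet M_0\otimes L_0)=2^{N-1}\,\mathbb E(a_0-\beta_{a_0-1})=2^{N-2}(a_0+1).$$
For $j\ge1$ we have $M_j=\mathcal O(-1)^n\oplus\mathcal O^{N-2-n}$ with $n=a_{j-1}+a_j-2\ge2a_j-1$. Hence
$$h^0(\textstyle\bigwedge^\bullet M_j\otimes L_j)=2^{N-2}\,\mathbb E(a_j-\beta_n)_+\le2^{N-2}\,\mathbb E(a_j-\beta_{2a_j-1})_+ .$$

The variable $W=a-\frac12-\beta_{2a-1}$ is symmetric, takes values in $\frac12+\mathbb Z$, and has variance $(2a-1)/4$. Therefore
$$\mathbb E(a-\beta_{2a-1})_+=\tfrac12\mathbb E|W|+\tfrac14\le\tfrac14\bigl(\sqrt{2a-1}+1\bigr)\le\tfrac12\sqrt a .$$
The $a_j$ are distinct and sum to $N$, so $h\le\sqrt{2N}$. Now (4) gives
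$$\nu(\psi)\le a_0+1+\tfrac12\sum_{j=1}^h\sqrt{a_j}\le\mu+2+\tfrac12\sqrt{hN}\le\mu+2+\tfrac34N^{3/4}.\qquad∎$$

### 2.3. Proof of Theorem 2.1

Regard $V$ as a subspace of $H^0(X,L)$, and choose $0\ne\sigma\in H^0(X,K_X-L)$. Apply Proposition 2.4 on a coordinate ball of $S$ outside the base locus of $V$. It gives a slice with $\nu\le\mu(S)+2+\frac34N^{3/4}$.

Perturb the two sections defining this slice to general sections $s_1,s_2$. Their full common zero scheme $\Gamma\subset X$ consists of $L^2$ reduced points, and $\sigma$ vanishes at none of them. It contains a small perturbation of the slice, so $\nu(\Gamma)$ satisfies the same bound.

For $c\in\operatorname{Sym}^3V$, the product $\sigma c$ is a section of $K_X+2L$. The global residue theorem [GH] gives, in local trivializations,
$$\sum_{x\in\Gamma}\frac{\sigma(x)}{\operatorname{Jac}(s_1,s_2)(x)}\,c(x)=0 .$$
So Lemma 2.2 applies to the evaluation functionals at the points of $\Gamma$, and $L^2\ge4N-4\nu(\Gamma)$. ∎

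## 3. Pencils of small genus

**Lemma 3.1.** *If $\mu=\mu(S)$ satisfies $\mu^2>2K^2$, then $S$ has a fibration of genus $g_0$ with $2g_0-2\le K^2/\mu$.*

*Proof.* Take a canonical divisor of multiplicity $\mu$ at a very general point $x$. Since $K$ is nef, one of its components $C$, of multiplicity $m\ge1$ at $x$, satisfies $K\cdot C\le mK^2/\mu$. The Hodge index theorem gives
$$C^2\le m^2K^2/\mu^2<m^2/2 .$$

Since $x$ is very general, $C$ moves in a nontrivial family of integral curves, each with a point of multiplicity at least $m$. Such a family satisfies $C^2\ge m(m-1)$ by [EL]. Hence $m=1$ and $C^2=0$. Distinct members of the family are then disjoint, so its general members are the general fibres of a fibration. Adjunction gives $2g_0-2=K\cdot C\le K^2/\mu$. ∎

**Proof of Theorem A.** Suppose $K^2<4\chi-10\chi^{3/4}$. Since $K^2>0$, we have $\chi^{1/4}>5/2$. Apply Theorem 2.1 to a subspace of dimension $\chi-1\le p_g$. As $L^2\le K^2$, we obtain
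$$4\chi-K^2\le4\mu+12+3\chi^{3/4}.$$
If $\mu^2\le2K^2<8\chi$, the right side is at most $4\sqrt{8\chi}+12+3\chi^{3/4}<9\chi^{3/4}$, a contradiction. So Lemma 3.1 gives a fibration with $2g_0-2<\sqrt{K^2/2}$, that is, $8(g_0-1)^2<K^2$. In particular $g_0<1+\sqrt{\chi/2}<\sqrt\chi$.

Suppose there were two such fibrations, with fibres $F_1$ and $F_2$. Then $(F_1+F_2)^2\ge2$ and $(K\cdot(F_1+F_2))^2<2K^2$, contrary to the Hodge index theorem.

Let $b$ be the genus of the base. The slope inequality [X1] states that
$$K^2-8(g_0-1)(b-1)\ge\Bigl(4-\frac4{g_0}\Bigr)\bigl(\chi-(g_0-1)(b-1)\bigr).$$
Since $b\ge0$, this gives $K^2>(4-4/g_0)\chi-4g_0$, which proves (1).

Next put $n=g+1$ and suppose $K^2\le a_g\chi-b_g$. By the arithmetic–geometric mean inequality,
$$4\chi-K^2\ge3\cdot\frac{4\chi}{3n}+17n^3\ge4\Bigl(\frac{64\cdot17}{27}\Bigr)^{1/4}\chi^{3/4}>10\chi^{3/4}.$$
So the first part applies. The function $\chi/t+t$ decreases for $0<t\le\sqrt\chi$. If $g_0\ge n$, then (1) would give $4\chi-K^2<4\chi/n+4n$, a contradiction. Hence $g_0\le g$.

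For sharpness, let $S_{n,m}$ be the double cover of $\mathbb P^1\times\mathbb P^1$ branched along a smooth curve of bidegree $(2n+2,2m+2)$. It has
$$K^2=4(n-1)(m-1),\qquad\chi=nm+1,$$
and a fibration of genus $n$. A curve $C$ not contained in a fibre has $K\cdot C\ge m-1$. So for $m\gg n$ there is no pencil of genus less than $n$. Taking $n=g+1$ and $m\to\infty$ gives $K^2/\chi\to4g/(g+1)$. ∎

## 4. Fibred threefolds

By Lemma 3.1,
$$\mu(S)\le\max\Bigl\{\sqrt{2K^2},\ \frac{K^2}{2\gamma(S)-2}\Bigr\}.$$
Noether's inequality gives $N\le K^2/2+2\le\frac52K^2$. Since $4\sqrt2+8+3(5/2)^{3/4}<20$, Theorem 2.1 implies
$$L^2\ge4N-\eta(S)K_S^2 \tag{5}$$
for every nonzero subspace of $H^0(S,K)$.

**Proof of Theorem D.** We use Xiao's method, as in [Oh, Ba]. The divisor $K_{T/B}$ and the bundle $\mathcal E=f_*\omega_{T/B}$ are nef, by theorems of Ohno and Fujita; see [Ba, §0]. We may assume $\mathcal E\ne0$.

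Let $\mathcal E_1\subset\dots\subset\mathcal E_\ell=\mathcal E$ be the Harder–Narasimhan filtration. Let $r_i=\operatorname{rk}\mathcal E_i$, let $t_1>\dots>t_\ell\ge0$ be the slopes of the graded pieces, and put $t_{\ell+1}=0$. Then
$$\deg\mathcal E=\sum_i r_i(t_i-t_{i+1}).$$

Choose a resolution $\pi:\widetilde T\to T$ on which each $\mathcal E_i$ generates an invertible subsheaf $\mathcal O(M_i)$ of $\omega_{\widetilde T/B}$. Let $X$ be a general fibre of $\widetilde T\to B$, and put $M_{\ell+1}=\pi^*K_{T/B}$. The classes $M_{i+1}-M_i$ are effective. The classes $D_i=M_i-t_iX$ are nef; for $i\le\ell$ this holds because $t_i$ is the minimal slope of $\mathcal E_i$.

Put $P_i=M_i|_X$. Then
$$D_{i+1}^3-D_i^3\ge(t_i-t_{i+1})(P_i^2+P_iP_{i+1}+P_{i+1}^2)\ge3(t_i-t_{i+1})P_i^2 .$$
For $i\le\ell$, the divisor $P_i$ is the moving part of an $r_i$-dimensional subspace of $H^0(S,K_S)$. Summing and using (5), we get
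$$K_{T/B}^3\ge12\deg\mathcal E-3\eta(S)\,t_1K_S^2 .$$
Also $K_{T/B}^3\ge M_{\ell+1}^2\cdot(D_1+t_1X)\ge t_1K_S^2$. The inequality follows.

For sharpness, take the double cover of $(\mathbb P^1)^3$ branched along a smooth divisor of degree $(2,2n+2,2m+2)$, fibred over the first factor. Its fibre is $S_{n,m}$, which has $\gamma=n$ for $m\gg n$. Its slope is $12(1-\frac1n)(1-\frac1m)$. ∎

## 5. The Severi inequality on the universal cover

We prove Theorem B. Let $G=\pi_1(S)$, let $\widetilde S$ be the universal cover, and let $x_0\in\widetilde S$ lie on no compact curve. Then $G$ is infinite. Let $\mathcal H$ be the Hilbert space of square-integrable holomorphic $2$-forms on $\widetilde S$. Atiyah's $L^2$-index theorem gives $0<\chi\le\dim_G\mathcal H<\infty$.

We use the standard properties of von Neumann dimension [Lü]: the rank–nullity formula for bounded module maps, and continuity along decreasing chains of finite-dimensional modules.

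We also use that nullity on a finite-dimensional module is upper semicontinuous under bounded strong convergence $D_n\to D$. Indeed, a weak limit $q$ of the kernel projections of the $D_n$ satisfies $0\le q\le1$ and $Dq=0$, so its trace is at most $\dim\ker D$.

### 5.1. Set-up

**Fields and marked points.** Fix a free ergodic measure-preserving action of $G$ on a probability space $\Omega$, for example the shift on $[0,1]^G$. A *field* $V$ is a measurable family of closed subspaces $V_\omega\subset\mathcal H$ with $V_{g\omega}=gV_\omega$. Let $\dim V$ be its dimension over $L^\infty(\Omega)\rtimes G$, and let $P_V$ be its family of orthogonal projections. By ergodicity, a nonzero field is nonzero almost everywhere.

A point $x\in\widetilde S$ and a measurable set $\Omega_0\subset\Omega$ define equivariant sets of *marked points*
$$\Pi_\omega=\{gx:\omega\in g\Omega_0\}.$$
An equivariant direct sum $\bigoplus_{y\in\Pi_\omega}W_{y,\omega}$ has dimension $\int_{\Omega_0}\dim W_{x,\omega}\,d\omega$.

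For a finite set $\Sigma\subset G\setminus\{1\}$, call $\Omega_0$ *$\Sigma$-sparse* if $g\Omega_0\cap\Omega_0=\emptyset$ for all $g\in\Sigma$. By freeness, every set of positive measure contains $\Sigma$-sparse sets of arbitrarily small positive measure.

**The exterior algebra.** Let $\mathcal R$ be the von Neumann algebra generated, in the tracial representation, by the canonical anticommutation relations over $\mathcal H^*$. Its generators $\iota_p$ depend linearly on $p\in\mathcal H^*$ and satisfy
$$\iota_p^2=0,\qquad \iota_p\iota_p^*+\iota_p^*\iota_p=\|p\|^2,\qquad\|\iota_p\|=\|p\|.$$
Unitaries of $\mathcal H$ induce trace-preserving automorphisms of $\mathcal R$. A finite-dimensional subspace $W^*\subset\mathcal H^*$ generates the matrix algebra $\operatorname{End}(\bigwedge^\bullet W)$, with its normalized trace and with $\iota_p$ acting by contraction.

Put
$$\mathcal N=L^\infty(\Omega)\,\bar\otimes\,\mathcal R,\qquad\mathcal M=\mathcal N\rtimes G,\qquad\mathcal F=L^2(\mathcal N).$$
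Right multiplication by $\mathcal N$ and the diagonal action of $G$ make $\mathcal F\otimes\mathcal H$ a Hilbert $\mathcal M$-module. Write $\mathcal F\otimes V$ for the image of $P_V$ in it. This submodule has dimension $\dim V$. The $\iota_p$ act by left multiplication.

**The Koszul matrix.** An *array* is a bounded measurable equivariant family of operators $E_\omega:\mathcal H\to\ell^2(G\times\mathbb N)$. If its rows are $e_i\in\mathcal H^*$, define
$$\Phi(E)\xi=\bigl(\iota_{e_i}(1\otimes e_i)\xi\bigr)_i,\qquad\xi\in\mathcal F\otimes\mathcal H .$$
This is a module map of norm at most $\|E\|^2$. It is a norm-continuous quadratic function of $E$.

Let $e_y$ be evaluation at $y\in\widetilde S$, defined up to a scalar. Fix an array $E^0$ whose rows are nonzero multiples of the $e_y$, for $y$ in a countable dense $G$-invariant set. The kernel of $\Phi(E^0P_V)$ on $\mathcal F\otimes V$ is
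$$Z(V)=\{\xi\in\mathcal F\otimes V:\ \iota_{e_yP_V}\,\xi(y)=0\text{ for all }y\}.$$
Put $z(V)=\dim Z(V)$. We will show that $4\chi-K^2\le16z(\mathcal H)$ and that $z(\mathcal H)=0$.

### 5.2. The index inequality

**Lemma 5.1.** $\ 4\chi-K^2\le16\,z(\mathcal H)$.

*Proof.* The base ideal of $\mathcal H$ is coherent and $G$-invariant, so it descends to $S$. Resolve it by $\pi:X\to S$. We obtain a line bundle $L\le\pi^*K$ whose pullback to $\widetilde X$ is generated by $\mathcal H$. The induced metric is invariant and semipositive, so $L$ is nef. Write $K_X=\pi^*K+\Delta$ with $\Delta\ge0$.

Evaluation in $L$ is nonzero at every $y\in\widetilde X$. The spaces $\mathcal A_y=\ker\iota_{e_y}=\operatorname{im}\iota_{e_y}\subset\mathcal F$ form an equivariant holomorphic bundle, with a smoothly split exact sequence
$$0\to\mathcal A\to\mathcal F\otimes\mathcal O\to\mathcal A\otimes L\to0 .$$
Taking Hilbert sums over $G$-orbits, we view these as bundles of finitely generated Hilbert $\mathcal M$-modules on $X$. The middle bundle is flat of dimension one. So the Chern character, taken with respect to the trace $\tau$, is
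$$\operatorname{ch}\mathcal A=(1+e^L)^{-1}=\tfrac12-\tfrac14L ,$$
with no term in degree four.

For such a holomorphic bundle $\mathcal W$, the $L^2$-index theorem [Sc, §§6–7] states that
$$h^0-h^1+h^2=\int_X\operatorname{td}(X)\operatorname{ch}\mathcal W,$$
where $h^i$ is the dimension of the module of harmonic $(0,i)$-forms. For $\mathcal W=\mathcal A\otimes\pi^*K$ it gives
$$h^0+h^2\ge\tfrac12\chi-\tfrac18L\cdot(\pi^*K-\Delta)\ge\tfrac12\chi-\tfrac18K^2 .$$
By definition, $h^0=z(\mathcal H)$.

Let $\theta$ be the linear $*$-anti-automorphism of $\mathcal N$ fixing $L^\infty(\Omega)$ and every $\iota_p$. It preserves $\tau$ and commutes with $G$. For the bilinear form $\tau(\theta(\alpha)\beta)$ on $\mathcal F$, each $\mathcal A_y$ is its own annihilator. Thus $\mathcal A^*\cong\mathcal F/\mathcal A\cong\mathcal A\otimes L$, compatibly with dimensions. By Serre duality for harmonic forms,
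$$h^2=h^0(\mathcal A\otimes\mathcal O(L+\Delta))\le h^0(\mathcal A\otimes K_X)=z(\mathcal H).$$
The lemma follows. ∎

### 5.3. Rescaling

Non-unitary operators on $\mathcal H$ need not induce automorphisms of $\mathcal R$. The next lemma replaces the $GL(V)$-invariance used in Section 2.

**Lemma 5.2.** *Let $P_1,\dots,P_s$ be the projections onto mutually orthogonal fields with sum $\mathcal H$. Let $R_t=\sum_i t^{w_i}P_i$ with $w_i\in\mathbb Z$. Then, for every array $E$ and every $t\ne0$,*
$$\dim\ker\Phi(ER_t)\ge\dim\ker\Phi(E).$$

*Proof.* Put $k=\dim\ker\Phi(E)$ and $h=\dim\mathcal H$. For $|t|=1$, the equivariant unitary $R_t$ induces a trace-preserving automorphism $\alpha$ of $\mathcal N$ that commutes with $G$, with $\alpha(\iota_p)=\iota_{pR_t}$. Then
$$\Phi(ER_t)=(\alpha\otimes1)\,\Phi(E)\,(\alpha^{-1}\otimes R_t).$$
So the nullity equals $k$ on the unit circle.

After multiplication by a power of $t$, the map $\Phi(ER_t)$ becomes a polynomial $D(t)$, of degree at most $d$ say. Let $Q_n$ be the module of polynomials $v$ of degree less than $n$, with coefficients in $\mathcal F\otimes\mathcal H$, such that $Dv=0$ identically. It suffices to impose this equation at $n+d$ points of the circle. Hence
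$$\dim Q_n\ge nh-(n+d)(h-k)\ge nk-dh .$$
For any $t$, evaluation $Q_n\to\ker D(t)$ has kernel isomorphic to $Q_{n-1}$. Thus $\dim Q_n\le n\dim\ker D(t)$. Let $n\to\infty$. ∎

### 5.4. Every field separates jets

**Lemma 5.3.** *There is a constant $C$ such that, for every integer $M\ge1$, some finite set $\Sigma\subset G\setminus\{1\}$ has the following property. If $\Omega_0$ is $\Sigma$-sparse of measure $\rho$, and a nonzero field $V$ vanishes to order at least $n$ at all points marked by $(x_0,\Omega_0)$, then $\rho nM\le C$.*

*Proof.* By Hörmander's estimates, there is an ample line bundle $H$ on $S$ whose $L^2$ sections on $\widetilde S$ have no common zero. Fix smooth metrics on $H$ and $K$. For a closed space $W$ of $L^2$ holomorphic sections, let $B_W$ be the sum of the pointwise squared norms of an orthonormal basis. Let $B_H$ be this function for the space of all such sections of $H$. It is smooth, positive and invariant.

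Choose a Kähler form $\kappa$ on $S$ so large that the following functions are all $\kappa$-plurisubharmonic: $\frac12\log B_W$ for every nonzero $W\subset\mathcal H$, and $\frac12\log(B_W/B_H)$ for every nonzero space $W$ of sections of $H$. Put $C=\int_S\kappa^2$, and use $dd^c=\frac i\pi\partial\bar\partial$.

Let $W$ consist of the sections of $H$ vanishing to order at least $M$ at $x_0$, and put $b=B_W/B_H$. The space $W$ has finite codimension, and $L^2$ holomorphic sections tend to zero at infinity together with their derivatives. So $b\to1$ in $C^2$ at infinity. The zero set of $b$ is therefore a compact analytic set, and by hypothesis $x_0$ is isolated in it.

There are compactly supported cut-off functions $\vartheta$ with uniformly bounded $C^2$ norm that equal $1$ on arbitrarily large compact sets. For a suitable one, the functions
$$\varphi^\epsilon=\tfrac12\vartheta\log\frac{b+\epsilon}{1+\epsilon}\qquad(0<\epsilon\le1)$$
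are all $\kappa$-plurisubharmonic. Let $\Sigma$ consist of the $g\ne1$ for which $g\operatorname{supp}\vartheta$ meets $\operatorname{supp}\vartheta$.

Given $\Omega_0$ and $V$, put
$$\varphi^\epsilon_\omega=\sum_{g:\ \omega\in g\Omega_0}\varphi^\epsilon\circ g^{-1},\qquad u^\epsilon_\omega=\tfrac12\log(B_{V_\omega}+\epsilon).$$
The summands have disjoint supports. Both functions are smooth, equivariant and $\kappa$-plurisubharmonic, with derivatives bounded uniformly in $\omega$. Consider the nonnegative forms
$$\Theta^\epsilon_\omega=(\kappa+dd^cu^\epsilon_\omega)\wedge(\kappa+dd^c\varphi^\epsilon_\omega).$$
Their average over $\Omega$ descends to $S$, where it differs from $\kappa^2$ by an exact form. So it has total mass $C$.

Fix a small ball $U$ about $x_0$ that embeds in $S$, and let $\omega\in\Omega_0$. As $\epsilon\downarrow0$, the two potentials on $U$ decrease, up to constants, to $\frac12\log B_{V_\omega}$ and $\frac12\log b$. These have Lelong numbers at least $n$ and $M$ at $x_0$, and the second has an isolated pole there.

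The product of the two limit currents is therefore defined, is the weak limit of $\Theta^\epsilon_\omega$, and has mass at least $nM$ at $x_0$ [De, Chapter III, §§4 and 7]. Hence $\liminf_{\epsilon\to0}\int_U\Theta^\epsilon_\omega\ge nM$. Fatou's lemma gives $\rho nM\le C$. ∎

**Lemma 5.4.** *Let $V$ be a nonzero field and let $m\ge1$. There is a point $x\in\widetilde S$ such that $V_\omega$ surjects onto the $m$-jets at $x$ with positive probability.*

*Proof.* Suppose not. Then almost every $V_\omega$ fails to surject at each point of a countable dense set, and hence at every point. For each finite-dimensional subspace of $V_\omega$, the diagram of Lemma 2.3 then has at most $m$ rows. So for every $n$, the image of $V_\omega$ in the $(n-1)$-jets at any point has dimension at most $mn$.

Put $d=\dim V$ and choose $M>2Cm/d$. Take $\Sigma$ from Lemma 5.3, and a $\Sigma$-sparse set $\Omega_0$ of measure $0<\rho<d/(2m)$. Let $n$ be the largest integer with $\rho mn<d$. Then $\rho n>d/(2m)$.

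The subfield of $V$ vanishing to order at least $n$ at the points marked by $(x_0,\Omega_0)$ has dimension at least $d-\rho mn>0$. But $\rho nM>C$, contradicting Lemma 5.3. ∎

### 5.5. Vanishing of the Koszul cycles

**Lemma 5.5.** *For every $\epsilon>0$, every nonzero field $V$ has a proper subfield $V'$ with*
$$z(V)-z(V')\le\epsilon\,(\dim V-\dim V').$$

*Proof.* Let $W$ be the space of polynomials of degree at most $m$ in two variables, and put $N=\binom{m+2}2$. Choose $m\ge1$ so large that $m+3+N^{3/4}\le\epsilon(N-1)$. By Proposition 2.4, there is a finite set $\Gamma\subset\mathbb C^2$ whose evaluation functionals on $W$ satisfy $\nu(\Gamma)\le m+2+N^{3/4}$.

**Step 1: nearly independent jets.** Take $x$ from Lemma 5.4. Choose coordinates at $x$ and transport them by $G$. This gives jet maps $J_{gx}:V_\omega\to W$. For each $\omega$, the Cauchy estimates show that $\sum_g\|J_{gx}J_x^*\|_{HS}^2<\infty$.

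So there are $c>0$, a finite set $\Sigma\subset G\setminus\{1\}$, and a set of positive measure on which
$$J_xJ_x^*\ge c,\qquad\sum_{g\notin\Sigma\cup\{1\}}\|J_{gx}J_x^*\|_{HS}^2\le c^2/N .$$
Choose a $\Sigma$-sparse subset $\Omega_0$ of this set, of measure $\rho>0$. Mark points by $(x,\Omega_0)$, and let $J:V_\omega\to\bigoplus_{y\in\Pi_\omega}W$ be the total jet map.

The block-diagonal part of $JJ^*$ is at least $c$. Its off-diagonal part $O$ has von Neumann trace $\operatorname{Tr}(O^*O)\le c^2\rho/N$. On $\ker JJ^*$ we have $\|Ov\|\ge c\|v\|$, so this kernel has dimension at most $\rho/N$. With $V'=\ker J$, we obtain
$$\dim V-\dim V'\ge\rho\,(N-1/N). \tag{6}$$

**Step 2: leading forms.** Let $V^k\subset V$ be the subfield vanishing to order at least $k$ at all marked points. Thus $V'=V^{m+1}$. Put $U_k=V^k\ominus V^{k+1}$ and $U=\bigoplus_{k=0}^mU_k$.

For a marked point $y$, define $\ell_y:U_\omega\to W$ by taking the degree-$k$ Taylor term at $y$ on $U_k$. The map $(\ell_y)_y:U_\omega\to\bigoplus_{y\in\Pi_\omega}W$ is bounded and injective. By (6), the set of $\omega\in\Omega_0$ for which $\ell_x$ is not surjective has measure at most $\rho/N$.

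**Step 3: degeneration.** Let $R_t$ act as $t^{-2k}$ on $U_k$, as $t^{-2m-1}$ on $V'$, and as $1$ on $V^\perp$. For small $t\ne0$, let $E_t$ be the array with two groups of rows:

- evaluation at the point with coordinates $t^2w$ near $y$, for each $y\in\Pi_\omega$ and $w\in\Gamma$;
- the rows of $t^{2m+1}E^0$.

All rows are multiples of evaluations, so $\Phi(E_tP_V)$ kills $Z(V)$. By Lemma 5.2, the map $\Phi(E_tP_VR_t)$ has nullity at least $z(V)$ on $\mathcal F\otimes V$.

By Taylor's formula and the Cauchy estimates, $E_tP_VR_t$ converges in norm as $t\to0$. The first group of rows tends to the functionals $f\mapsto(\ell_yP_Uf)(w)$. The second group tends to $E^0P_{V'}$. Upper semicontinuity gives
$$z(V)\le z(V')+\dim Z_U,$$
where $Z_U\subset\mathcal F\otimes U$ is the kernel defined by the first group of limit rows.

The map $(\ell_y)_y$ embeds $Z_U$ into a sum $\bigoplus_{y\in\Pi_\omega}Z_y$. Here $Z_y\subset L^2(\mathcal R)\otimes W$ is the kernel defined by the rows at $y$. If $\ell_y$ is surjective, it embeds $W^*$ in $\mathcal H^*$, and these rows give exactly the matrix $\Phi_\Gamma$ over $\operatorname{End}(\bigwedge^\bullet W)\subset\mathcal R$. In that case $\dim_{\mathcal R}Z_y=\nu(\Gamma)$. In every case $\dim_{\mathcal R}Z_y\le N$. Therefore
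$$\dim Z_U\le\rho\,\nu(\Gamma)+N\cdot\frac\rho N\le\rho\,(m+3+N^{3/4})\le\epsilon\rho\,(N-1).$$
Together with (6), this proves the lemma. ∎

**Proof of Theorem B.** Fix $\epsilon>0$, and consider the fields $V$ satisfying
$$z(V)-\epsilon\dim V\ \ge\ z(\mathcal H)-\epsilon\dim\mathcal H .$$
This class is closed under intersections of chains. Indeed, the intersection $V$ of a chain is the intersection of a decreasing sequence $V_n$ from that chain. Then $\dim V_n\to\dim V$, and $\Phi(E^0P_{V_n})\to\Phi(E^0P_V)$ boundedly and strongly. Hence $z(V)\ge\limsup z(V_n)$.

By Zorn's lemma the class has a minimal member. By Lemma 5.5 this member is zero. So $z(\mathcal H)\le\epsilon\dim\mathcal H$ for every $\epsilon>0$, and $z(\mathcal H)=0$. Lemma 5.1 now gives $K^2\ge4\chi$. ∎

## 6. Fundamental groups

**Proof of Theorem C.** Suppose first that $G=\pi_1(S)$ is finite, of order $n>(10/\varepsilon)^4$. The universal cover $S'$ has $\chi'=n\chi$ and
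$$4\chi'-K_{S'}^2=\varepsilon\chi'>10\chi'^{3/4}.$$
Theorem A gives a fibration of $S'$, of genus $g_0$. By (1) we have $\varepsilon\chi'<8\chi'/g_0$, so $g_0<8/\varepsilon$. The base is $\mathbb P^1$, because $q(S')=0$. By uniqueness of the fibration, $G$ acts on the base.

Every finite subgroup of $PGL_2(\mathbb C)$ has an orbit of size at most $12$ on $\mathbb P^1$. The stabilizer in $G$ of a point of this orbit acts freely on the scheme-theoretic fibre. Its order therefore divides $g_0-1$, by multiplicativity of the Euler characteristic. Since $\varepsilon<4$,
$$n\le12(g_0-1)<96/\varepsilon<(10/\varepsilon)^4,$$
a contradiction. This proves the bound in case 1.

Now suppose that $\pi_1(S)$ is infinite. Campana and Kollár [Ca, Ko] construct an almost holomorphic map $S\dashrightarrow\operatorname{Sh}(S)$ with connected fibres. It contracts a subvariety through a very general point exactly when the fundamental group of the normalization of that subvariety has finite image in $\pi_1(S)$.

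By Theorem B, every point of the universal cover lies on a compact curve, so $\dim\operatorname{Sh}(S)\le1$. Since $\pi_1(S)$ is infinite, the dimension is $1$. An almost holomorphic map to a curve is a morphism. We obtain a fibration $S\to B$ such that, for a general fibre $F$, the image of $\pi_1(F)$ in $\pi_1(S)$ is finite. The standard exact sequence
$$\pi_1(F)\to\pi_1(S)\to\pi_1^{\rm orb}(B)\to1,$$
where the orbifold structure records the multiple fibres, gives case 2.

An infinite orbifold group of a compact curve contains, with finite index, the fundamental group of a curve of positive genus. This proves Conjecture 2. It also shows that in case 2 the surface has an irregular étale cover.

No surface with $p_g=0$ and $K^2\le3$ has such a cover. For $K^2\le2$ the algebraic fundamental group is known to be finite [MP1, Introduction], and for $K^2=3$ the statement is [MP1, Theorem 1.2]. These surfaces therefore fall under case 1. ∎

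**Remark.** The first half of this proof applies to every finite Galois étale cover $S'$ with $q(S')=0$. So if $S$ has no irregular étale cover, then $|\pi_1^{\rm alg}(S)|\le(10/\varepsilon)^4$. Together with [MP2, Proposition 5.3.3], this proves the algebraic form of Conjecture 2 without Section 5.
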